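# Large Time Existence and the Bending Limit for Thin Convex Shells

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider three-dimensional nonlinear elastodynamics in a shell of thickness $h$ whose mid-surface has positive Gauss curvature and a free edge. The loads are in the bending scaling and satisfy a smallness condition independent of $h$. We prove that smooth solutions exist for times of order $1/h$, with $W^{2,\infty}$ bounds uniform in $h$. As $h\to0$ they converge to the unique solution of the dynamic nonlinear bending theory, an evolution equation on the isometric immersions of the mid-surface. Displacements and rotations need not tend to zero with $h$.

**Key words:** Nonlinear elastodynamics, shell theory, isometric immersion, dimension reduction, boundary layer

**AMS-Classification:** Primary: 74B20. Secondary: 35L70, 35B25, 74K25

## 1 Introduction

This paper concerns the vibrations of a thin open shell, such as a bowl, made of a nonlinearly elastic material. We ask whether smooth motions last as long as the slow bending vibrations, and which two-dimensional equation they obey as the thickness $h$ tends to zero.

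The static theory indicates what to expect. Let $\Omega_h$ be the shell, $S$ its mid-surface and $n$ the unit normal of $S$. Consider the elastic energy $\frac1h\int_{\Omega_h}W(\nabla y)\,dx$. For energies of order $h^4$ or less, the $\Gamma$-limit is of von Kármán type or linear [12]. For convex $S$ it is also linear between $h^4$ and $h^2$ [13]. In these regimes the displacement vanishes with $h$, up to rigid motions.

Finite deformations appear for forces and energies of order $h^2$. Friesecke, James, Mora and Müller [8] showed that the limit energy is then finite only on isometric immersions $z\colon S\to\mathbb R^3$, where it equals
$$\frac1{24}\int_SQ_2(\Pi^z-\Pi),\qquad Q_2(G)=\min_{c\in\mathbb R^3}Q_3\big(G+\operatorname{sym}(c\otimes n)\big).\tag{1.1}$$
Here $Q_3(A)=D^2W(\mathrm{Id})(A,A)$, and $\Pi,\Pi^z$ are the second fundamental forms of $S$ and $z$.

The kinetic energy is of order $h^2$ when velocities are of order $h$. We therefore pass from the physical time $\tau$ to $t=h\tau$. For a body force $h^2f$ the equation of motion becomes
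$$\partial_t^2y-h^{-2}\operatorname{div}DW(\nabla y)=f .$$
Formally its limit is the Lagrangian system with potential (1.1) on the set of isometric immersions.

We justify this limit for every smooth compact surface of positive curvature with nonempty boundary. The shell is traction-free, has a rounded rim and starts from rest. Given $T$, we assume that $f$ is smooth and small, with a threshold independent of $h$. Theorem 3.1 gives smooth solutions for $0\le\tau\le T/h$. Theorem 4.1 shows that they converge, with strong convergence of the scaled strains, to the unique solution of the isometric dynamics.

The published convergence results for nonlinear elastodynamics in thin domains that we know of concern displacements that vanish with $h$. Abels, Mora and Müller proved large time existence [3] and convergence [4] for plates in the von Kármán and linear regimes. Abels and Ameismeier [1, 2] treated rods in a linear regime. Qin and Yao [16] obtained the von Kármán limit for shells, and Cianci and Schmidt [5] for rods, assuming that suitable solutions exist. Large time existence for shells is recorded as open in [1]. In the bending regime, Neukamm and Richter [15] derived a viscoelastic rod model without inertia. For linearly elastic flexural shells see [6, 19].

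Our proof uses the energy method of Koch [9]. As in [3], we keep the divergence form, differentiate in time and in tangential directions, and recover the other derivatives by ellipticity. In [3] the uniform estimates rest on $|\nabla y-\mathrm{Id}|\le\varepsilon h$, which fails here. This causes two difficulties.

First, the differentiated equations contain terms $h^{-1}\Sigma:\nabla v^T\nabla w$, in which the scaled stress $\Sigma$ and both gradients are of order one. On a convex surface every strain is the linearized strain of some displacement [13]. From this we build a corrector that turns such terms into inertial terms, which can be integrated by parts in time. The shell is thus treated as a system with a strong constraining force, in the spirit of Ebin [7].

Second, the corrector requires uniform $W^{2,\infty}$ bounds. Inextensional motions do not in general satisfy the free edge conditions. This was Love's objection to Rayleigh's theory of bells, which Lamb and Basset answered with a boundary layer of width $\sqrt h$, cf. [14]. A further layer has width $h$. One expects the curvature to change by order one in both, so $W^{2,\infty}$ is the borderline regularity. We do not construct the layers. The balance of moments and the Gauss equation show that near the edge the energy density is a derivative in the direction normal to the edge, up to controlled errors. Two cut-off arguments, at the scales $\sqrt h$ and $h$, then give the bound. The second resembles Toupin's proof of Saint-Venant's principle [17].

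Section 2 contains the notation and the corrector. Section 3 states and proves the existence theorem, and Section 4 treats the limit $h\to0$. The appendix concerns existence for fixed $h$.

## 2 Notation and Preliminaries

Let $S\subset\mathbb R^3$ be the interior of a smooth, compact, connected, oriented surface with nonempty boundary and positive Gauss curvature up to the boundary. Adding collars gives connected surfaces $S\Subset S'\Subset S''$ of positive curvature. We write $p$ for a point of $S$ and for the inclusion map. For $v,w\colon S\to\mathbb R^3$ let $dv\cdot dw$ be the symmetric tensor $\frac12(v_{,a}\cdot w_{,b}+v_{,b}\cdot w_{,a})$, where commas denote partial derivatives. For an immersion $z$ with unit normal $\nu$ we set $\Pi^z=dz\cdot d\nu$. We orient $S$ so that $\Pi=dp\cdot dn$ is positive definite.

Points near $S$ are written $x=p+sn(p)$, and $x$ also denotes the identity map. Functions on $S$ are extended independently of $s$. Let $r$ be the distance in $S$ to $\partial S$. On a fixed collar $\{r<4\ell\}$ we use coordinates $(r,\theta)$, where $\theta$ is arclength on $\partial S$ and $p_{,r}\times p_{,\theta}$ points along $n$.

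Fix a smooth open convex set $\omega\subset(0,\infty)\times(-\frac12,\frac12)$ that is symmetric in the second variable, contains $(1,\infty)\times(-\frac12,\frac12)$, and has $0\in\partial\omega$. The shell is the smooth domain
$$\Omega_h=\{p+sn(p):p\in S,\ (r(p)/h,s/h)\in\omega\},$$
with outer normal $n_h$.

The function $W$ is smooth near $SO(3)$ and frame indifferent, $DW(\mathrm{Id})=0$, and $\mathbb C=D^2W(\mathrm{Id})$ is positive definite on symmetric matrices. Thus $W(F)=\widehat W(\frac12(F^TF-\mathrm{Id}))$ with $\widehat W$ smooth near $0$.

Throughout, $h$ is small, and the constants in $\lesssim$ and $O(\cdot)$ depend only on $S,\omega,W$. We use the product $(v,w)=\frac1h\int_{\Omega_h}v\cdot w\,dx$ with norm $\|\cdot\|$, and set
$$b(v,w)=\operatorname{sym}(\nabla v^T\nabla w),\qquad e(w)=b(x,w),\qquad\mathcal T(\Sigma,v,w)=h^{-1}(\Sigma,b(v,w)).$$

Cover $\Omega_h$ by cells $D$, the parts of $\Omega_h$ over coordinate rectangles with sides comparable to $h$. Rectangles that meet $\{r\le h\}$ are taken to reach from $r=0$ to at least $r=2h$. Each $D$ lies in a cell $D^*$ of the same kind that contains all points of $\Omega_h$ within a large fixed multiple of $h$ from $D$. The $D^*$ have bounded overlap. After dilation by $1/h$, the Poincaré, Korn, Sobolev and local elliptic estimates hold on the cells with uniform constants. Put
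$$\|v\|_{j,D}^2=\sum_{i\le j}\frac{h^{2i}}{|D|}\int_D|\nabla^iv|^2,\qquad\|v\|_{j,2}^2=h^2\sum_D\|v\|_{j,D}^2,\qquad\|v\|_{j,\infty}=\max_D\|v\|_{j,D},$$
and $|v|_{j,q}=\sum_{i\le2}\|\nabla^iv\|_{j,q}$. The norms $\|\cdot\|_{0,2}$ and $\|\cdot\|$ are equivalent. For $j\in\{0,2\}$ and $q\in\{2,\infty\}$ we have
$$\|vw\|_{j,q}\lesssim\|v\|_{2,\infty}\|w\|_{j,q},\qquad\|v\|_\infty\lesssim\|v\|_{2,\infty}\le h^{-1}\|v\|_{2,2},\qquad\big\|\sup_s|v|\big\|_{L^2(S)}\lesssim\|v\|_{2,2}.\tag{2.1}$$

With $A_{D^*}$ the mean value on $D^*$, define
$$[A]^2=\sum_D\|A-A_{D^*}\|_{0,D^*}^2,\qquad\|v\|_X=\|v\|+\|\nabla v\|+[\nabla v].$$
The norm $\|\cdot\|_X$ acts as an $H^2$ norm on scales above $h$. Clearly
$$[A]\lesssim\min(\|\nabla A\|,h^{-1}\|A\|),\qquad[AB]\lesssim\|A\|_{W^{1,\infty}}(\|B\|+[B]).\tag{2.2}$$

Let $\Phi_h\colon\overline S\to S$ be the time-$2h$ flow of a smooth vector field that equals $\partial_r$ near $\partial S$. Let $Mv(p)$ be the standard mollification of $v$ over the ball of radius $h/4$ about $\Phi_h(p)$. Then $dMv=(M\nabla v)\,d\Phi_h$ and $\Phi_h=p+O(h)$ in $C^2$. Estimating cell by cell gives
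$$\|Mv\|_{L^2(S)}+h\|M\nabla v\|_{L^2(S)}\lesssim\|v\|,\qquad\|dMA\|_{L^2(S)}+h^{-1}\|A-MA\|\lesssim[A].\tag{2.3}$$
In particular $\|Mv\|_{H^2(S)}\lesssim\|v\|_X$. Likewise $\|Mv\|_{W^{2,\infty}}\lesssim\|v\|_{W^{2,\infty}}$.

The first lemma is a variant of Korn's inequality in thin domains, cf. [10].

**Lemma 2.1.** *For $v\in H^1(\Omega_h)^3$ we have $\|v\|_X\lesssim\|v\|+[e(v)]$.*

*Proof.* Korn's inequality on $D^*$, applied to $v-e(v)_{D^*}x$, gives $[\nabla v]\lesssim[e(v)]$. Let $A_0$ be the mean of $M\nabla v$ over $S$. By (2.3) and Poincaré's inequality, there is a constant vector $c$ with
$$\|\nabla v-A_0\|+\|Mv-A_0\Phi_h-c\|_{L^2(S)}\lesssim[\nabla v].$$
Since $S$ lies in no plane, $|A_0|\lesssim\|A_0\Phi_h+c\|_{L^2(S)}\lesssim\|v\|+[\nabla v]$. ∎

**Lemma 2.2.** *Let $v,H$ be smooth, and let $B=\mathbb Ce(v)+H$ satisfy $Bn_h=0$ on $\partial\Omega_h$. For $j\in\{0,2\}$ and $q\in\{2,\infty\}$,*
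$$\|\nabla^2v\|_{j,q}\lesssim h^{-1}\|B\|_{0,q}+\|\operatorname{div}B\|_{j,q}+\|\nabla H\|_{j,q}.$$

*Proof.* Fix $D$. Subtract an affine map so that $v$ and $\nabla v$ have mean zero on $D^*$. If $B$ is kept fixed, this changes $H$ by a constant. Korn's and Poincaré's inequalities give
$$\|\nabla v\|_{0,D^*}+\|H\|_{0,D^*}\lesssim\|B\|_{0,D^*}+h\|\nabla H\|_{0,D^*}.$$
The local estimate for the traction problem $\operatorname{div}\mathbb Ce(v)=\operatorname{div}(B-H)$, $\mathbb Ce(v)n_h=-Hn_h$ reads
$$h\|\nabla^2v\|_{j,D}\lesssim h\|\operatorname{div}B\|_{j,D^*}+\|H\|_{j+1,D^*}+\|\nabla v\|_{0,D^*}.$$
Combine the two and take the $\ell^q$ norm over the cells. ∎

For a symmetric tensor $A$ on $S'$ let $\mathcal CA=\epsilon^{ac}\epsilon^{bd}\nabla_c\nabla_dA_{ab}$, where $\epsilon$ is the area form. Let $Y$ be the space of restrictions to $S$ of tensors $A\in H^1(S')$ with $\mathcal CA\in L^2(S')$, with the quotient norm. For $A=dv\cdot dw$ one has, in any coordinates,
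$$A_{22,11}+A_{11,22}-2A_{12,12}=2v_{,12}\cdot w_{,12}-v_{,11}\cdot w_{,22}-v_{,22}\cdot w_{,11}.\tag{2.4}$$
The left-hand side is the principal part of $\mathcal CA$ up to a smooth factor. We extend functions from $S$ to $S'$ by a reflection operator bounded on $L^2$, $H^2$ and $W^{2,\infty}$. Then (2.4) gives $\|dv\cdot dw\|_Y\lesssim\|v\|_{W^{2,\infty}}\|w\|_{H^2}$.

Solvability of $dp\cdot dk=A$ in $L^2$ on elliptic discs is proved in [13, Section 3], by extension and unique continuation. We use these two devices to obtain the bounds needed here.

**Lemma 2.3.** *(a) For $A\in Y$ there is $k\in H^2(S)^3$ with $dp\cdot dk=A$ and $\|k\|_{H^2}\lesssim\|A\|_Y$.*

*(b) There is a bilinear map $k_0\colon W^{2,\infty}(S)^3\times H^2(S)^3\to H^2(S)^3$ with*
$$dp\cdot dk_0(v,w)=dv\cdot dw,\qquad\|k_0(v,w)\|_{H^j}\lesssim\|v\|_{W^{2,\infty}}\|w\|_{H^j},\quad j=0,1,2.$$

*Proof.* The formal adjoint of $k\mapsto dp\cdot dk$ is $\mathcal D\sigma=-\operatorname{div}\sigma+(\sigma:\Pi)n$. We claim that
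$$\|\sigma\|_{L^2}\lesssim\|\mathcal D\sigma\|_{L^2}\qquad\text{for symmetric }\sigma\in C_c^\infty(S').\tag{2.5}$$
Write $\sigma=\sigma_0+\frac12(\sigma:\Pi)\Pi^{-1}$. Then $\sigma_0:\Pi=0$ and $\|\operatorname{div}\sigma_0\|_{H^{-1}(S'')}\lesssim\|\mathcal D\sigma\|_{L^2}$. In coordinates conformal for $\Pi$, $\operatorname{div}\sigma_0$ takes the form $2\bar\partial\zeta+c_1\zeta+c_2\bar\zeta$ with $\zeta=\sigma_0^{11}-i\sigma_0^{12}$. By ellipticity,
$$\|\sigma_0\|_{L^2}\lesssim\|\operatorname{div}\sigma_0\|_{H^{-1}(S'')}+\|\sigma_0\|_{H^{-1}(S'')}.$$
A solution of the homogeneous equation on $S''$ that vanishes outside $\overline{S'}$ is zero, by Carleman's unique continuation theorem [18]. The usual compactness argument therefore removes the last term, which proves (2.5).

Suppose that $|\int A:\sigma|\le C_A\|\mathcal D\sigma\|_{L^2}$ for all such $\sigma$. By the Riesz theorem, $dp\cdot dk=A$ has exactly one distributional solution on $S'$ in the closure of the range of $\mathcal D$. It is linear in $A$ and satisfies $\|k\|_{L^2}\le C_A$. By (2.5) we may take $C_A\lesssim\|A\|_{L^2}$. For $A=dv\cdot dw$ we have
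$$\int A:\sigma=-\int w\cdot\big(dv(\operatorname{div}\sigma)+\sigma:\nabla^2v\big),$$
so we may also take $C_A\lesssim\|v\|_{W^{2,\infty}}\|w\|_{L^2}$.

Now let $A\in H^1(S')$ and $\mathcal CA\in L^2(S')$. Write $k=k'+k_3n$ with $k'$ tangential, so that $\operatorname{sym}\nabla k'+k_3\Pi=A$. Korn's inequality gives $k'\in H^1_{loc}$. Commuting covariant derivatives shows that $\mathcal C\operatorname{sym}\nabla$ has order one. Hence $\mathcal C(k_3\Pi)\in L^2_{loc}$. This operator has the elliptic principal part $\operatorname{cof}\Pi:\nabla^2k_3$, so $k_3\in H^2_{loc}$. Korn's inequality then gives $k'\in H^2_{loc}$.

The corresponding interior estimates prove (a), and (b) for $j=2$. The case $j=0$ was shown above, and $j=1$ follows by interpolation. ∎

Let $\mathcal Y$ be the space of symmetric $3\times3$ matrix fields $A\in H^1(S)$ whose tangential part $A_{\tan}$ lies in $Y$, with norm $\|A\|_{H^1}+\|A_{\tan}\|_Y$. For symmetric $\Sigma$ on $\Omega_h$ define
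$$\|\Sigma\|_*=\|\Sigma\|+\sup_{\|A\|_{\mathcal Y}\le1}h^{-1}(\Sigma,A),\qquad\|\Sigma\|_\sharp=\sup_{\|v\|_X,\|w\|_X\le1}\mathcal T(\Sigma,v,w).$$

**Lemma 2.4.** *Let $y=x+u$, with $\|u\|_{W^{2,\infty}}$ below a constant independent of $h$. There is a bilinear map $K_y$ such that $k=K_y(v,w)$ satisfies*
$$\|k\|\lesssim\|v\|_{W^{2,\infty}}\|w\|,\qquad\|k\|_X+h^{-1}\|b(y,k)-b(v,w)\|\lesssim\|v\|_{W^{2,\infty}}\|w\|_X.\tag{2.6}$$
*If $y,v,w$ depend on $t$, then*
$$\partial_tk=K_y(\partial_tv,w)+K_y(v,\partial_tw)-K_y(\partial_tu,k).\tag{2.7}$$
*Moreover,*
$$|\mathcal T(\Sigma,v,w)|\lesssim\|\Sigma\|_*\|v\|_{W^{2,\infty}}\|w\|_X,\tag{2.8}$$
$$\|\Sigma\|_*\lesssim\|\Sigma\|+\sup_{\|\varphi\|_X\le1}\mathcal T(\Sigma,y,\varphi).\tag{2.9}$$

*Proof.* Let $A\in\mathcal Y$, and let $\bar k\in H^2(S)^3$ satisfy $dp\cdot d\bar k=A_{\tan}$. There is a unique $c\colon S\to\mathbb R^3$ with $\operatorname{sym}(d\bar k+c\otimes n)=A$, and it is pointwise linear in $(d\bar k,A)$. By Lemma 2.1 and (2.2), the lift $\varphi=\bar k+sc$ satisfies
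$$\begin{aligned}\|\varphi\|&\lesssim\|\bar k\|_{L^2}+h\|\bar k\|_{H^1}+h\|A\|_{L^2},\\\|\varphi\|_X+h^{-1}\|e(\varphi)-A\|&\lesssim\|\bar k\|_{H^2}+\|A\|_{H^1}.\end{aligned}\tag{2.10}$$

Let $A(v,w)$ have tangential part $dMv\cdot dMw$, and let its other components be those of $\operatorname{sym}((M\nabla v)^TM\nabla w)$. By (2.3) and (2.4),
$$\begin{aligned}\|A(v,w)\|_{\mathcal Y}+h^{-1}\|b(v,w)-A(v,w)\|&\lesssim\|v\|_{W^{2,\infty}}\|w\|_X,\\h\|A(v,w)\|_{L^2}&\lesssim\|v\|_{W^{2,\infty}}\|w\|.\end{aligned}$$
This proves (2.8).

Let $K(v,w)$ be the lift for $A=A(v,w)$ and $\bar k=k_0(Mv,Mw)$. By (2.3), (2.10) and Lemma 2.3(b), it satisfies (2.6) with $y=x$. Define
$$K_y(v,w)=\big(\mathrm{Id}+K(u,\cdot)\big)^{-1}K(v,w).$$
The Neumann series converges in both $\|\cdot\|$ and $\|\cdot\|_X$. Since $b(y,k)=e(k+K(u,k))+O(h\|k\|_X)$ in the norm $\|\cdot\|$, we obtain (2.6). Differentiating $k+K(u,k)=K(v,w)$ gives (2.7).

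Finally let $\|A\|_{\mathcal Y}\le1$, and let $\varphi$ be the lift of the solution from Lemma 2.3(a). Then
$$h^{-1}(\Sigma,A)=\mathcal T(\Sigma,y,\varphi)-\mathcal T(\Sigma,u,\varphi)+O(\|\Sigma\|).$$
The second term is absorbed by means of (2.8), which proves (2.9). ∎

## 3 Long-Time Existence for Thin Shells

### 3.1 Main Result

Let $f\in C^\infty(\mathbb R\times\overline S)^3$ vanish for $t\le0$, and set $|f|_T=\|f\|_{C^{20}([0,T]\times\overline S)}$. We seek $y=x+u$ with
$$\partial_t^2y-h^{-2}\operatorname{div}DW(\nabla y)=f\quad\text{in }\Omega_h,\tag{3.1}$$
$$DW(\nabla y)n_h=0\quad\text{on }\partial\Omega_h,\qquad u=0\quad\text{for }t\le0.\tag{3.2}$$
The scaled strain and stress are
$$E=\frac{\nabla y^T\nabla y-\mathrm{Id}}{2h},\qquad\Sigma=h^{-1}D\widehat W(hE).$$

**Theorem 3.1.** *There are $h_0,\delta_0,C_0>0$, depending only on $S,\omega,W$, with the following property. If $T>0$ and $e^{C_0T}|f|_T\le\delta_0$, then for every $0<h\le h_0$ the problem (3.1)–(3.2) has a unique solution $y_h\in C^\infty([0,T]\times\overline{\Omega_h})^3$. For $0\le j\le11$ and $0\le t\le T$ it satisfies*
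$$\|\partial_t^j(y_h-x)(t)\|_{W^{2,\infty}(\Omega_h)}+\|\partial_t^jE_h(t)\|_{L^\infty(\Omega_h)}\le C_0e^{C_0t}|f|_T.$$

The load may depend on $h$, so all smaller scalings are covered too, including the von Kármán scaling. It may also be switched off, after which the shell vibrates freely.

For fixed $h$ we use the following consequence of [9], see the appendix.

**Theorem 3.2.** *There is $\delta_1>0$, independent of $h$, such that (3.1)–(3.2) has a unique maximal smooth solution with $|\nabla u|<\delta_1$ on an interval $[0,T_h)$, $T_h>0$. If $T_h<\infty$, then $\sup_{t<T_h}\|\nabla u\|_\infty=\delta_1$ or $\int_0^{T_h}\|\nabla_{x,t}^2u\|_\infty\,dt=\infty$.*

The rest of this section is devoted to uniform bounds for this solution.

### 3.2 Estimates for the Differentiated System

With $g=\partial_t^2u-f$, the weak form of the problem is
$$(g,\varphi)+\mathcal T(\Sigma,y,\varphi)=0\qquad\text{for all }\varphi\in H^1(\Omega_h)^3.\tag{3.3}$$

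Let $Z_0=\partial_t$. Let $Z_1$ be $\partial_\theta$ times a cut-off in $r$ that equals $1$ for $r\le3\ell$. Let $Z_2,Z_3,\dots$ be finitely many smooth vector fields with compact support in $S$ that span the tangent planes on $\{r\ge\ell/2\}$. We extend them by requiring that their flows keep $s$ fixed. The flows then preserve $\mathbb R\times\Omega_h$.

For a word $\alpha=(j_1,\dots,j_l)$ of length $|\alpha|=l$, the subscript $\alpha$ denotes the iterated Lie derivative $L_{Z_{j_1}}\cdots L_{Z_{j_l}}$. Equivalently, we pull back by the composition of the flows with times $\lambda_1,\dots,\lambda_l$ and apply $\partial_{\lambda_1}\cdots\partial_{\lambda_l}$ at $\lambda=0$. Here $x,y,u$ are functions, $E$ is a covariant tensor, $\Sigma$ is a contravariant tensor density, $g$ is a density, and $P=h^{-1}\nabla y\,\Sigma$ is a vector density.

Both (3.3) and $h\partial_tE=b(y,\partial_tu)$ are invariant under these pull-backs. Therefore
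$$(g_\alpha,\varphi)+\sum\mathcal T(\Sigma_\beta,y_\gamma,\varphi)=0,\tag{3.4}$$
$$h\partial_tE_\alpha=\sum b(y_\beta,\partial_tu_\gamma).\tag{3.5}$$
The sums run over all splittings of $\alpha$ into complementary subwords $\beta,\gamma$. Equation (3.4) says that $\operatorname{div}P_\alpha=g_\alpha$ and $P_\alpha n_h=0$.

Induction on $|\alpha|$ gives
$$hE_\alpha=e(u_\alpha)+H,\qquad h\Sigma_\alpha=\mathbb Ce(u_\alpha)+H,\qquad h^2P_\alpha=\mathbb Ce(u_\alpha)+H.\tag{3.6}$$
Each $H$ is a finite sum of multilinear terms $c(x,\nabla u)[\nabla u_{\gamma_1},\dots,\nabla u_{\gamma_i}]$ with smooth $c$ and total order at most $|\alpha|$. In each term either $i\ge2$, or $i=1$ and $|\gamma_1|<|\alpha|$. Similarly, for $\alpha\ne\emptyset$,
$$\Sigma_\alpha=D^2\widehat W(hE)E_\alpha+\Xi_\alpha.\tag{3.7}$$
Here $\Xi_\alpha$ is a sum of terms $h^{i-1}c(x,hE)[E_{\gamma_1},\dots,E_{\gamma_i}]$, $i\ge1$, of total order at most $|\alpha|$, in which every factor has order less than $|\alpha|$.

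Define
$$\mathcal E=|f|_T+\sum_{|\alpha|\le20}\big(\|u_\alpha\|+\|\partial_tu_\alpha\|+\|E_\alpha\|\big),\qquad\Lambda=\sum_{|\beta|\le11}\big(|u_\beta|_{2,\infty}+\|E_\beta\|_\infty+\|\Sigma_\beta\|_\sharp\big).$$
Until the end of Section 3.3 we assume that
$$\mathcal E+\Lambda\le\delta\quad\text{on }[0,T'],\qquad T'\le T,\quad T'<T_h.\tag{3.8}$$
The number $\delta$ is small depending on $S,\omega,W$, and $h$ is small depending on $\delta$. The implicit constants do not depend on $\delta$. In a product of total order at most $21$, at most one factor has order above $11$. The other factors are bounded by (3.8).

**Lemma 3.3.** *Under (3.8) we have:*

*(a) $\|u_\alpha\|_X+\|\Sigma_\alpha\|\lesssim\mathcal E$ for $|\alpha|\le20$.*

*(b) $\|\Sigma_\alpha\|_*\lesssim\mathcal E$ for $|\alpha|\le19$.*

*(c) $|u_\alpha|_{2,2}+\|E_\alpha\|_{2,2}+\|\Sigma_\alpha\|_{2,2}+\|u_\alpha\|_{W^{1,\infty}}\lesssim\mathcal E$ for $|\alpha|\le16$.*

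*(d) $|u_\alpha|_{2,\infty}+\|\Sigma_\alpha\|_\infty+h\|\nabla E_\alpha\|_\infty\lesssim\mathcal E+\sum_{|\gamma|\le|\alpha|}\|E_\gamma\|_\infty$ for $|\alpha|\le11$.*

*Proof.* We use induction on $|\alpha|$ in each part.

(a) The bound for $\Sigma_\alpha$ follows from (3.7). Lemma 2.1, (2.2) and (3.6) give
$$\|u_\alpha\|_X\lesssim\|u_\alpha\|+[hE_\alpha]+[H]\lesssim\mathcal E+\delta\|u_\alpha\|_X+\sum_{|\gamma|<|\alpha|}\|u_\gamma\|_X.$$

(b) Use (2.9) and (3.4), noting that $\|g_\alpha\|\lesssim\mathcal E$ for $|\alpha|\le19$. In the terms with $\gamma\ne\emptyset$ write $y_\gamma=x_\gamma+u_\gamma$. Estimate (2.8) applies to $x_\gamma$, and to $u_\gamma$ if $|\gamma|\le11$. The remaining terms are at most $\|\Sigma_\beta\|_\sharp\|u_\gamma\|_X\lesssim\delta\mathcal E$.

(c) By (2.1),
$$\|\nabla H\|_{j,q}\lesssim\delta|u_\alpha|_{j,q}+\sum_{|\gamma|<|\alpha|}|u_\gamma|_{j,q}.$$
Lemma 2.2 with $B=h^2P_\alpha$ therefore yields
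$$|u_\alpha|_{j,q}\lesssim\sum_{|\gamma|\le|\alpha|}\big(h\|P_\gamma\|_{0,q}+h^2\|g_\gamma\|_{j,q}+\|u_\gamma\|_{0,q}+\|\nabla u_\gamma\|_{0,q}\big).\tag{3.9}$$
Since $hP_\alpha=\sum\nabla y_\gamma\Sigma_\beta$, the case $(j,q)=(0,2)$ gives $|u_\alpha|_{0,2}\lesssim\mathcal E$ for $|\alpha|\le19$. Hence $\|g_\alpha\|_{2,2}\lesssim\mathcal E$ for $|\alpha|\le17$. The case $(2,2)$ gives $|u_\alpha|_{2,2}\lesssim\mathcal E$ for these $\alpha$. Differentiating (3.6) gives the bounds for $E_\alpha$ and $\Sigma_\alpha$.

For $|\alpha|\le16$, the trace of $\nabla u_\alpha$ on $S$ and its first $Z_j$-derivatives are $O(\mathcal E)$ in $H^1(S)$, by (2.1). The trace is therefore $O(\mathcal E)$ in $L^\infty$. In the collar this follows from the one-dimensional Sobolev inequality in $r$ and in $\theta$. Finally, the variation of $\nabla u_\alpha$ in $s$ is at most $h\|\nabla^2u_\alpha\|_\infty\lesssim\mathcal E$. The same argument bounds $u_\alpha$.

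(d) Use (3.9) with $(j,q)=(2,\infty)$ and $h^2\|g_\gamma\|_{2,\infty}\le h\|g_\gamma\|_{2,2}$, together with (3.6) and (3.7). ∎

As in the proof of (b), for $|\beta|\le19$, $|\gamma|\le20$ and $|\beta|+|\gamma|\le21$ we get
$$|\mathcal T(\Sigma_\beta,u_\gamma,w)|\lesssim\delta\mathcal E\|w\|_X,\qquad|\mathcal T(\Sigma_\beta,x_\gamma,w)|\lesssim\mathcal E\|w\|_X.\tag{3.10}$$
The second bound holds for every fixed word $\gamma$.

Stresses of order $20$ are handled by the corrector. Put
$$\mathcal J(t)=\mathcal E(t)\int_0^t\mathcal E+\int_0^t\mathcal E^2.$$

**Lemma 3.4.** *Let $|\alpha|,|\beta|,|\gamma|\le20$ and $|\beta|+|\gamma|\le21$. Let $v$ be $u_\beta$ or $x_\beta$, and let $w=u_\gamma$. Then*
$$\Big|\int_0^t\mathcal T(\Sigma_\alpha,v,w)\Big|\lesssim\mathcal J(t).$$

*Proof.* Let $k=K_y(v,w)$, with the arguments interchanged if $v=u_\beta$ and $|\beta|>|\gamma|$. The first argument is then $x_\beta$ or has order at most $10$. By (2.6), (2.7) and (3.8),
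$$\|k\|_X+\|\partial_tk\|+h^{-1}\|b(y,k)-b(v,w)\|\lesssim\mathcal E.$$
Since $k(0)=0$, also $\|k(t)\|\lesssim\int_0^t\mathcal E$. Now (3.4) and (3.10) give
$$\mathcal T(\Sigma_\alpha,v,w)=\mathcal T(\Sigma_\alpha,y,k)+O(\mathcal E^2)=-(g_\alpha,k)+O(\mathcal E^2).$$
Here $g_\alpha=\partial_tV+O(|f|_T)$, where $V$ is a combination of the $\partial_tu_{\alpha'}$, $|\alpha'|\le20$, with smooth coefficients. Thus $\|V\|\lesssim\mathcal E$, and one integration by parts in time proves the claim. ∎

**Lemma 3.5.** *Under (3.8), $\mathcal E(t)\le Ce^{Ct}|f|_T$ on $[0,T']$.*

*Proof.* All terms of $\mathcal E$ other than $|f|_T$ are $O(\int_0^t\mathcal E)$, except $\|\partial_tu_\alpha\|$ and $\|E_\alpha\|$ with $|\alpha|=20$. For such $\alpha$ we test (3.4) with $\partial_tu_\alpha$ and use (3.5):
$$(g_\alpha,\partial_tu_\alpha)+(\Sigma_\alpha,\partial_tE_\alpha)=\sum_{\beta\ne\emptyset}\mathcal T(\Sigma_\alpha,y_\beta,\partial_tu_\gamma)-\sum_{\gamma\ne\emptyset}\mathcal T(\Sigma_\beta,y_\gamma,\partial_tu_\alpha).$$
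We have $\|\partial_t\Xi_\alpha\|\lesssim\mathcal E$, hence $\|\Xi_\alpha\|\lesssim\int_0^t\mathcal E$. By (3.7) the left-hand side equals
$$\frac d{dt}\Big[\tfrac12\|\partial_tu_\alpha\|^2+\tfrac12\big(D^2\widehat W(hE)E_\alpha,E_\alpha\big)+(\Xi_\alpha,E_\alpha)\Big]+O(\mathcal E^2).$$
The time integral of the first sum is $O(\mathcal J)$ by Lemma 3.4. In the second sum we split $y_\gamma=u_\gamma+x_\gamma$.

*Terms with $u_\gamma$.* For $\gamma=\alpha$ the term is
$$\tfrac12\tfrac d{dt}\mathcal T(\Sigma,u_\alpha,u_\alpha)-\tfrac12\mathcal T(\partial_t\Sigma,u_\alpha,u_\alpha).$$
For $|\gamma|\le19$ it is
$$\tfrac d{dt}\mathcal T(\Sigma_\beta,u_\gamma,u_\alpha)-\mathcal T(\partial_t\Sigma_\beta,u_\gamma,u_\alpha)-\mathcal T(\Sigma_\beta,\partial_tu_\gamma,u_\alpha).$$
In both cases (3.10) and Lemma 3.4 bound the time integral by $C(\delta\mathcal E(t)^2+\mathcal J)$.

*Terms with $x_\gamma$.* These vanish unless $\alpha$ contains a spatial field. Since $\partial_t$ commutes with all fields, we may then write $u_\alpha=Zu_{\alpha'}$ with $Z$ spatial and $|\alpha'|=19$. Integration by parts along $Z$ gives
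$$\mathcal T(\Sigma_\beta,x_\gamma,\partial_tu_\alpha)=-\mathcal T(L_Z\Sigma_\beta,x_\gamma,\partial_tu_{\alpha'})-\mathcal T(\Sigma_\beta,Zx_\gamma,\partial_tu_{\alpha'}).$$
Both terms are $O(\mathcal E^2)$ by (3.10), except the first when $|\beta|=19$. In that case $|\gamma|=1$, and Lemma 3.4 applies.

Altogether, for small $\delta$,
$$\mathcal E(t)^2\lesssim U(t):=|f|_T^2+\Big(\int_0^t\mathcal E\Big)^2+\int_0^t\mathcal E^2.$$
Hence $U'\lesssim U$, and the claim follows. ∎

### 3.3 Estimates near the Edge

It remains to bound $\Lambda$ by $\mathcal E$. We fix a time and work in the collar $\{r<3\ell\}$, with indices $i,j\in\{r,\theta,s\}$ and $a,b\in\{r,\theta\}$. Let $J$ be the Jacobian of these coordinates. Let $E_{ij}$ be the covariant components of $E$, and let $\sigma^{ij}$ be $J$ times the contravariant components of $\Sigma$. Set
$$P^i=h^{-1}\sigma^{ij}y_{,j},\qquad\langle F\rangle=\frac1h\int F\,ds,\qquad IF=\int_0^rF\,dr',$$
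where the $s$-integral runs over the fibre of $\Omega_h$.

Let $z=y|_{s=0}$, with normal $\nu$, and define
$$\kappa=\Pi^z-\Pi,\qquad\varepsilon_{ab}=E_{ab}|_{s=0},\qquad\rho=y-z-s\nu,$$
$$N^{ij}=h^{-1}\langle\sigma^{ij}\rangle,\qquad\chi=I^2N^{\theta\theta},\qquad\mu=\langle\tfrac sh\sigma^{rr}\rangle.$$
Thus $\chi$ plays the role of an Airy function, and $\mu$ is a bending moment.

Test (3.3) with a smooth field $\zeta$ times an arbitrary function of $(r,\theta)$. This gives
$$\partial_a\langle P^a\cdot\zeta\rangle=\langle P^i\cdot\zeta_{,i}\rangle+\langle Jg\cdot\zeta\rangle,\qquad\langle P^r\cdot\zeta\rangle|_{r=0}=0.\tag{3.11}$$
Inserting $y=z+s\nu+\rho$ in the definition of $E$ gives, with $\varepsilon_{is}=\kappa_{is}=0$,
$$E_{ij}=\varepsilon_{ij}+\frac sh\kappa_{ij}+\frac1h\operatorname{sym}(y_{,i}\cdot\rho_{,j})+\frac{s^2}{2h}(\nu_{,i}\cdot\nu_{,j}-n_{,i}\cdot n_{,j})-\frac{\rho_{,i}\cdot\rho_{,j}}{2h}.\tag{3.12}$$

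Each of these quantities $F$ can be formed from the pulled-back fields $x,y,\Sigma,g$ as well. We define $F_\beta$ by differentiating in $\lambda$, as before. This operation obeys the Leibniz rule and commutes with $\partial_i$, $I$ and $\langle\cdot\rangle$. All identities of this subsection hold for the pulled-back fields, with coefficients such as $\Pi$ and $J$ depending smoothly on $\lambda$.

We write $F\in\mathcal B_l$ if $\|\partial_\theta^iF_\beta\|_\infty\lesssim\mathcal E$ for all $|\beta|\le11$ and $i\le l$. We write $F\in\mathcal R_l$ if, for the same $\beta$ and $i$, the function $\sup_{\theta,s}|\partial_\theta^iF_\beta|$ is $O(\mathcal E)$ in $L^2(0,3\ell)$. Both classes are stable under multiplication by smooth functions and by elements of $\mathcal B_l$. Also $\mathcal B_l\subset\mathcal R_l$, and $I$ maps $\mathcal R_l$ and $\mathcal R_l\cdot\mathcal R_l$ into $\mathcal B_l$. Lemma 3.3(c), (2.1) and the Sobolev inequality in $\theta$ give
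$$E,\sigma,\nabla^2u\in\mathcal R_4,\qquad u,\nabla u,\nu-n,hE,h\sigma,h\nabla^2u\in\mathcal B_4,\qquad g\in\mathcal B_2.\tag{3.13}$$
By (3.8), $\mathcal B_0$ is also stable under multiplication by $E$, $\sigma$ and $\nabla^2u$.

**Lemma 3.6.** *(a) $\chi\in\mathcal R_4$, and $IN^{ij}\in\mathcal R_4$ for $(i,j)\ne(\theta,\theta)$.*

*(b) The quantities $\kappa_{a\theta}$, $\langle\sigma^{rj}\rangle$ and $\mu-\Pi_{\theta\theta}\chi$ belong to $\mathcal B_0$.*

*(c) There is a function $\tilde\varepsilon(r,\theta)$ with*
$$\tilde\varepsilon-\varepsilon_{\theta\theta}\in\mathcal B_0,\qquad h\tilde\varepsilon_{,rr}+\Pi_{\theta\theta}\kappa_{rr}-\mathcal Q\in\mathcal B_0.$$
*Here $\mathcal Q$ is a smooth function of $(r,\theta,h\varepsilon,h\partial\varepsilon)$ that vanishes to second order in $(h\varepsilon,h\partial\varepsilon)$.*

*Proof.* (a) Let $\xi$ be a test function in the collar, and let $I^*\xi=\int_r^{3\ell}\xi\,dr'$, which is also defined for $r<0$. Let $A$ have only the component $A_{ij}=A_{ji}=I^*\xi$ with $(i,j)\ne(\theta,\theta)$, or only the component $A_{\theta\theta}=I^*I^*\xi$. The operator $\mathcal C$ applies $\partial_r^2$ only to $A_{\theta\theta}$. Hence $\|A\|_{\mathcal Y}\lesssim\|\xi\|_{L^2_rH^2_\theta}$. Moreover,
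$$h^{-1}(\Sigma_\alpha,A)=\int N^{ij}_\alpha A_{ij}\,dr\,d\theta+O\big((|\Sigma_\alpha|,|A|)\big).\tag{3.14}$$
By Lemma 3.3(b), $\chi_\alpha$ and these $IN^{ij}_\alpha$ are $O(\mathcal E)$ in $L^2_rH^{-2}_\theta$ for $|\alpha|\le19$. Since $Z_1=\partial_\theta$ in the collar, (a) follows.

(b) The claim for $\kappa_{a\theta}=-u_{,a\theta}\cdot\nu-p_{,a\theta}\cdot(\nu-n)$ follows from (3.13).

Let $q^a=\langle P^a\rangle$, $m^a=\langle(y-z)\times P^a\rangle$ and $\psi=Iq^\theta$. In (3.11) take $\zeta=c$ and $\zeta=c\times(y-z)$ with $c$ constant. Using the symmetry of $\sigma$, we obtain
$$q^r=I\langle Jg\rangle-\psi_{,\theta},\qquad\partial_am^a+z_{,a}\times q^a=\langle(y-z)\times Jg\rangle,\qquad m^r|_{r=0}=0.$$
Since $hq^\theta\in\mathcal R_4$, the first identity gives $hq^r\in\mathcal B_0$. Also $hq^r-\langle\sigma^{rj}\rangle x_{,j}|_{s=0}\in\mathcal B_0$. Hence $\langle\sigma^{rj}\rangle\in\mathcal B_0$.

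Next,
$$z_{,a}\times q^a=z_{,r}\times I\langle Jg\rangle+\partial_r(z_{,\theta}\times\psi)-\partial_\theta(z_{,r}\times\psi).$$
We have $m^\theta\in\mathcal R_4$, so applying $I$ to the balance of moments gives
$$m^r+z_{,\theta}\times\psi-\partial_\theta I(z_{,r}\times\psi)\in\mathcal B_0.\tag{3.15}$$

To compute $\psi$, let $y^0_{,j}=y_{,j}|_{s=0}$ and write
$$q^\theta=N^{\theta j}y^0_{,j}+\big\langle\sigma^{\theta j}h^{-1}(y_{,j}-y^0_{,j})\big\rangle.$$
By (3.13), the primitive of the last term lies in $\mathcal B_4$. For $j\ne\theta$, part (a) gives
$$I(N^{\theta j}y^0_{,j})=(IN^{\theta j})y^0_{,j}-I\big((IN^{\theta j})\partial_ry^0_{,j}\big)\in\mathcal R_4.$$
For $j=\theta$ we have
$$I(\chi_{,rr}z_{,\theta})=\chi_{,r}z_{,\theta}-\chi z_{,r\theta}+I(\chi z_{,rr\theta}).$$
Thus $\psi-\chi_{,r}z_{,\theta}\in\mathcal R_3$. Write $z_{,r}\times z_{,\theta}=J_z\nu$. One more integration by parts gives
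$$I(z_{,r}\times\psi)-\chi J_z\nu\in\mathcal B_3.$$

Now take the scalar product of (3.15) with $z_{,\theta}$. The second term drops out, and $z_{,\theta}\cdot\partial_\theta(\chi J_z\nu)=J_z\Pi^z_{\theta\theta}\chi$. In $m^r$ we may replace $y-z$ by $s\nu$ and $(y_{,a},y_{,s})$ by $(z_{,a},\nu)$, with an error in $\mathcal B_0$ by (3.13). This gives $z_{,\theta}\cdot m^r-J_z\mu\in\mathcal B_0$. Hence
$$\mu-\Pi^z_{\theta\theta}\chi\in\mathcal B_0.$$
Since $\Pi^z_{\theta\theta}$ is bounded below, all $\chi_\beta$ with $|\beta|\le11$ are bounded. So $\kappa_{\theta\theta}\chi\in\mathcal B_0$, and (b) follows.

(c) The metric of $z$ is $\mathsf g=dp\cdot dp+2h\varepsilon$. By (2.4), its Gauss equation reads
$$\det(\Pi^z_{ab})=-\tfrac12(\mathsf g_{\theta\theta,rr}+\mathsf g_{rr,\theta\theta}-2\mathsf g_{r\theta,r\theta})+c(\mathsf g)[\partial\mathsf g,\partial\mathsf g].$$
Subtract the same equation for $p$. Modulo $\mathcal B_0$, the left-hand side becomes $\Pi_{\theta\theta}\kappa_{rr}$, by (b). Since $h\varepsilon\in\mathcal B_4$, the right-hand side becomes
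$$-h\varepsilon_{\theta\theta,rr}+h\partial_r(2\varepsilon_{r\theta,\theta}+c^{ab}\varepsilon_{ab})+\mathcal Q$$
with smooth $c^{ab}$. Take $\tilde\varepsilon=\varepsilon_{\theta\theta}-I(2\varepsilon_{r\theta,\theta}+c^{ab}\varepsilon_{ab})$. ∎

The next lemma is the central estimate.

**Lemma 3.7.** *Under (3.8), $\|E_\beta\|_\infty\lesssim\mathcal E$ for $|\beta|\le11$.*

*Proof.* On $\{r\ge\ell\}$ the claim follows from Lemma 3.3(c), (2.1) and the Sobolev inequality on the surfaces $\{s=\text{const}\}$.

Set $L_{-1}=\mathcal E$ and $L_l=\mathcal E+\sum_{|\gamma|\le l}\|E_\gamma\|_\infty$. We show that $L_l\lesssim L_{l-1}$ for $0\le l\le11$. Fix $l$, assume $L:=L_l>0$, and put
$$G=L_{l-1}+\delta L,\qquad\vartheta=\frac G{2L}\in[\delta/2,1].$$

*Step 1: A differential inequality.* For $|\gamma|\le11$ we have
$$|\sigma_\gamma|+|\kappa_\gamma|+|\chi_\gamma|+|\tilde\varepsilon_\gamma|+h|\nabla E_\gamma|+h^{-1}|\nabla\rho_\gamma|+h^{-2}|\rho_\gamma|\lesssim L_{|\gamma|}.\tag{3.16}$$
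This follows from Lemmas 3.3(d) and 3.6. For $\rho$ one uses
$$\rho=\int_0^s\big(u_{,s}-(\nu-n)\big)\,ds',\qquad\rho_{,s}=(y^0_{,s}-\nu)+\int_0^su_{,ss}\,ds'.$$
Here $y^0_{,s}-\nu$ is a smooth function of $(p,\nabla u)$ applied linearly to $hE$, because $y_{,s}\cdot y_{,a}=2hE_{as}$ and $|y_{,s}|^2=1+2hE_{ss}$. The same formulas give $\rho/h\in\mathcal B_1$ and $\nabla\rho\in\mathcal B_0$.

Fix $\theta$ and a word $\beta$ of length $l$. Apply the $\beta$-derivative to the constitutive law, to (3.12), and to the relations of Lemma 3.6. A term in which a derivative hits a smooth coefficient is $O(L_{l-1})$, by (3.16). Also $\mathcal Q_\beta=O(\delta L)$. Dropping the subscript $\beta$ until the end of Step 3, we obtain
$$\sigma=J\mathbb CE+O(G),\qquad hP^i=\sigma^{ij}x_{,j}+O(G),$$
$$E_{ij}=\varepsilon_{ij}+\tfrac sh\kappa_{ij}+h^{-1}\operatorname{sym}(x_{,i}\cdot\rho_{,j})+O(G).$$
With primes denoting $\partial_r$, the quantities
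$$\langle\sigma^{rj}\rangle,\quad\kappa_{a\theta},\quad h^{-1}\rho_{,\theta},\quad\mu-\Pi_{\theta\theta}\chi,\quad\tilde\varepsilon-\varepsilon_{\theta\theta},\quad h\tilde\varepsilon''+\Pi_{\theta\theta}\kappa_{rr}$$
are all $O(G)$. Since $\langle\sigma^{\theta\theta}\rangle=h\chi''$, it follows that
$$\begin{aligned}\langle\sigma^{ij}E_{ij}\rangle&=h\chi''\varepsilon_{\theta\theta}+\mu\kappa_{rr}+\langle P^i\cdot\rho_{,i}\rangle+O(GL)\\&=h(\chi''\tilde\varepsilon-\chi\tilde\varepsilon'')+\langle P^i\cdot\rho_{,i}\rangle+O(GL).\end{aligned}$$

By (3.4), identity (3.11) also holds for the differentiated fields. We use it with $\zeta=\rho$. The term $\partial_\theta\langle P^\theta\cdot\rho\rangle$ is $O(GL)$, because $h^2|\partial_\theta P^\theta|\lesssim\mathcal E$, $|\rho|\lesssim h^2L$, $h|P^\theta|\lesssim L$ and $|\rho_{,\theta}|\lesssim hG$. So is $\langle Jg\cdot\rho\rangle$. With $\mathsf e(r)=\langle|E|^2\rangle^{1/2}$ we conclude that
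$$c\,\mathsf e^2\le F_1'+F_2'+CGL,\qquad F_1=h(\chi'\tilde\varepsilon-\chi\tilde\varepsilon'),\qquad F_2=\langle P^r\cdot\rho\rangle.\tag{3.17}$$
Both $F_1$ and $F_2$ vanish at $r=0$.

We have $|\chi|+|\tilde\varepsilon|\lesssim L$ and $|\chi''|+|\tilde\varepsilon''|\lesssim L/h$. Interpolation gives $|\chi'|+|\tilde\varepsilon'|\lesssim L/\sqrt h$. Therefore
$$|F_1|\lesssim\sqrt h\,L(|\chi|+|\tilde\varepsilon|),\qquad|F_2|\lesssim hL(\mathsf e+G).\tag{3.18}$$

*Step 2: The scale $\sqrt h$.* Let $\mathsf w=\mathsf e+|\chi|+|\tilde\varepsilon|$. Then $\mathsf w\lesssim L$ everywhere. For $r\ge h$ we also have $\mathsf w\lesssim\mathsf e+G$, since $|\chi|\lesssim|\mu|+G$ and $E_{\theta\theta}=\tilde\varepsilon+O(G)$.

Let $\eta=(1-|r-r_0|/d)_+$, where $0\le r_0\le2\ell$ and $d=(h/\vartheta)^{1/2}$. For $h$ small depending on $\delta$ we have $\sqrt h\le d\le\ell$. Multiply (3.17) by $\eta^2$ and integrate by parts over $r>0$. By (3.18),
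$$\int\eta^2\mathsf w^2\lesssim\sqrt{h/d}\;L\Big(\int\eta^2\mathsf w^2\Big)^{1/2}+dGL+hL^2.$$
Hence
$$\int\eta^2\mathsf w^2\lesssim hL^2/d+dGL\lesssim\sqrt h\,L^2\vartheta^{1/2}.$$
Let $m=|\chi(r_0)|+|\tilde\varepsilon(r_0)|$. By the Lipschitz bound, $\eta\mathsf w\gtrsim m$ on an interval of length $c\sqrt h\,m/L$. So $m^3\lesssim L^3\vartheta^{1/2}$, that is,
$$|\chi|+|\tilde\varepsilon|\lesssim L\vartheta^{1/6}\qquad\text{for }r\le2\ell.$$

*Step 3: The scale $h$.* By Step 2, $F_1'=h(\chi''\tilde\varepsilon-\chi\tilde\varepsilon'')=O(L^2\vartheta^{1/6})$ for $r\le2\ell$. We repeat the cut-off argument with $r_0\le\ell$ and $d=4h\vartheta^{-1/12}$, integrating only $F_2'$ by parts. This gives
$$\int\eta^2\mathsf e^2\lesssim h^2L^2/d+dL^2\vartheta^{1/6}\lesssim hL^2\vartheta^{1/12}.$$
Let $m=|E(r_0,\theta,s_0)|$. Since $|\nabla E|\lesssim L/h$ and $\omega$ is convex, $\eta|E|\gtrsim m$ on a part of the cross-section of area $c(hm/L)^2$. So the left-hand side is at least $chm^4/L^2$, and $m\lesssim L\vartheta^{1/48}$.

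*Step 4: Conclusion.* Taking all $\theta$ and all words of length $l$, we find
$$L\lesssim L_{l-1}+L\vartheta^{1/48}\lesssim L\vartheta^{1/48}.$$
Thus $\vartheta\ge c_*>0$ with $c_*$ independent of $\delta$. This means $L_{l-1}+\delta L\ge2c_*L$. For $\delta\le c_*$ we get $L\lesssim L_{l-1}$. ∎

**Corollary 3.8.** *Under (3.8), $\Lambda\lesssim\mathcal E$.*

*Proof.* Let $|\beta|\le11$. By Lemmas 3.3(d) and 3.7 and by (3.16), the quantities $|u_\beta|_{2,\infty}$, $\|\Sigma_\beta\|_\infty$ and $\|\chi_\beta\|_\infty$ are $O(\mathcal E)$. It remains to bound $\|\Sigma_\beta\|_\sharp$.

Let $\|v\|_X,\|w\|_X\le1$, and let $A=A(v,w)$ be as in the proof of Lemma 2.4. By (2.3), $(|b(v,w)-A|,1)\lesssim h$. With (3.14) we get
$$\mathcal T(\Sigma_\beta,v,w)=\int N_\beta^{ij}A_{ij}+O(\mathcal E),$$
where $N_\beta$ is regarded as a tensor density on all of $S$. We split the integral with a cut-off $\eta(r)$ that equals $1$ for $r\le2\ell$ and is supported in $\{r<3\ell\}$.

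Compactly supported $H^2$ fields belong to $\mathcal Y$. By Lemma 3.3(b), the derivatives of $N_\beta$ up to order $8$ are therefore $O(\mathcal E)$ in $H^{-2}(\{r>\ell/2\})$. Thus $|N_\beta|\lesssim\mathcal E$ for $r\ge\ell$, which bounds the part with $1-\eta$.

In the collar, $A$ and $\partial A$ are bounded in $L^2_rL^1_\theta$, because $H^1\subset L^\infty_rL^2_\theta$. For $(i,j)\ne(\theta,\theta)$ we integrate by parts once in $r$ and use Lemma 3.6(a). The remaining term equals $\int\eta\chi_\beta A_{\theta\theta,rr}+O(\mathcal E)$. By (2.4),
$$A_{\theta\theta,rr}+\partial_\theta(A_{rr,\theta}-2A_{r\theta,r})$$
is bounded in $L^1$. The bounds $\|\chi_\beta\|_\infty\lesssim\mathcal E$ and $\chi\in\mathcal R_1$ finish the proof. ∎

### 3.4 Uniform Bounds and Proof of Theorem 3.1

Fix $\delta$ so small that the preceding lemmas hold and that (3.8) implies $\|\nabla u\|_\infty\le\delta_1/2$. Then fix $h_0$. The function $\mathcal E+\Lambda$ is continuous in time and equals $|f|_T$ at $t=0$. As long as (3.8) holds, Lemma 3.5 and Corollary 3.8 give
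$$\mathcal E(t)+\Lambda(t)\le Ce^{Ct}|f|_T.\tag{3.19}$$
For $C_0\ge C$ and small $\delta_0$, the right-hand side is at most $\delta/2$ on $[0,T]$. By continuity, (3.19) holds on $[0,T]\cap[0,T_h)$. It bounds $\nabla^2_{x,t}u$ in $L^\infty$, so Theorem 3.2 implies $T_h>T$. The stated estimate follows from (3.19). ∎

## 4 The Limit of Vanishing Thickness

For an immersion $z$ with normal $\nu$ let $\kappa=\Pi^z-\Pi$ and $R=dz+\nu\otimes n$. Let $\overline E=\kappa+\operatorname{sym}(c\otimes n)$ be the minimizing matrix in (1.1). Then $\mathcal L\kappa:=\mathbb C\overline E$ is tangential and linear in $\kappa$, and $Q_2(\kappa)=\mathcal L\kappa:\kappa$. On $S$, $\nabla^2$ denotes the covariant Hessian.

The limit problem is d'Alembert's principle for (1.1):
$$dz\cdot dz=dp\cdot dp,\qquad z(0)=p,\qquad\partial_tz(0)=0,\tag{4.1}$$
$$\int_S(\partial_t^2z-f)\cdot\varphi-\frac1{12}\int_S\mathcal L\kappa:(\nu\cdot\nabla^2\varphi)=0\tag{4.2}$$
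for all $t$ and all $\varphi\in H^2(S)^3$ with $dz(t)\cdot d\varphi=0$.

**Theorem 4.1.** *Let $f$ be independent of $h$ and satisfy the assumption of Theorem 3.1, with $\delta_0$ decreased if necessary. Then (4.1)–(4.2) has exactly one solution $z\in C^2([0,T];C^2(\overline S))^3$. As $h\to0$,*
$$\sup_{0\le t\le T}\Big(\|y_h-z\|_\infty+\|\partial_ty_h-\partial_tz\|_\infty+\|\nabla y_h-R\|_\infty+\big\|E_h-\tfrac sh\overline E\big\|\Big)\to0.$$

*Proof. Step 1: Compactness.* Let $z_h=y_h|_{s=0}$. By (3.19), the $Z$-derivatives of $z_h-p$ up to order $11$ are $O(\delta_0)$ in $W^{2,\infty}(S)$. A subsequence converges in $C^2([0,T];C^1(\overline S))$ to a map $z$ with the same bounds. Since $E_h$ and $\nabla^2y_h$ are bounded, $z$ satisfies (4.1), and the first three convergences hold along this subsequence.

For the isometry $z$ we have $\nabla^2z=-\Pi^z\nu$ and, by (2.4), $\det\Pi^z=\det\Pi$. In the collar this gives
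$$\Pi^z_{rr}=\frac{\det(\Pi_{ab})+(\Pi^z_{r\theta})^2}{\Pi^z_{\theta\theta}}.$$
So $z_{,rr}$ is a smooth function of $p$, $dz$ and $dz_{,\theta}$. By induction, the tangential bounds give bounds on the normal derivatives. In particular $z-p=O(\delta_0)$ in $C^5([0,T]\times\overline S)$.

*Step 2: Strong convergence.* Fix $t$. As in the recovery sequence of [8], let
$$\hat y=z+s\nu+\tfrac12s^2Rc.$$
Its scaled strain is $\hat E=\frac sh\overline E+O(h)$, and $\hat u=\hat y-x$ is $O(\delta_0)$ in $W^{2,\infty}$. For $w_h=y_h-\hat y$ we have $\|w_h\|\to0$ and
$$h(E_h-\hat E)=b(y_h,w_h)-\tfrac12b(w_h,w_h)=e(w_h)+\tfrac12b(u_h+\hat u,w_h).$$
By Lemma 2.1 and (2.2), $\|w_h\|_X\lesssim\|w_h\|+\|E_h-\hat E\|$. Testing (3.3) with $w_h$ gives
$$(\Sigma_h,E_h-\hat E)=-(g_h,w_h)-\tfrac12\mathcal T(\Sigma_h,w_h,w_h).$$
Since $\Sigma_h=\mathbb CE_h+O(h)$ and $\|\Sigma_h\|_\sharp\lesssim\delta_0$, we obtain
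$$\|E_h-\hat E\|^2\lesssim\big|\big(\tfrac sh\mathcal L\kappa,E_h-\hat E\big)\big|+o(1).\tag{4.3}$$

Identity (3.12) and the bounds $|\rho|\lesssim h^2$, $|\nabla\rho|\lesssim h$ hold in every chart of $S$. For $r>h$ they give
$$\big\langle\tfrac sh(E_h)_{ab}\big\rangle=\tfrac1{12}(\Pi^{z_h}-\Pi)_{ab}+\operatorname{sym}\big(z_{h,a}\cdot\partial_b\langle h^{-2}s\rho\rangle\big)+O(h).$$
The function $\langle h^{-2}s\rho\rangle$ is $O(h)$ and has bounded derivatives. So the right-hand side tends weakly to $\kappa_{ab}/12$, and the right-hand side of (4.3) tends to zero. Hence
$$\big\|E_h-\tfrac sh\overline E\big\|+\|w_h\|_X\to0.\tag{4.4}$$
The convergence of the strains is uniform in $t$, because they are uniformly Lipschitz in time.

*Step 3: The limit equation.* Consider the symmetric bilinear forms $\mathcal T(\Sigma_h(t),\cdot,\cdot)$ on $H^2(S)^3$. By (3.19), they and their time derivatives have norm $O(\delta_0)$. Along a further subsequence they converge pointwise to forms $\mathcal N(t)$, which are Lipschitz in $t$ and have norm $O(\delta_0)$. If $dv\cdot dw=0$, then $b(v,w)=0$, and so $\mathcal N(v,w)=0$.

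Let $\varphi\in C^\infty(\overline S)^3$. Define $\xi$ by $\xi\cdot\nu=0$ and $\xi\cdot z_{,a}=-\nu\cdot\varphi_{,a}$, and let $\hat\varphi=\varphi+s\xi$. In the coordinates $(p,s)$ we have
$$b(\hat y,\hat\varphi)=b(z,\varphi)+sA_1+O(s^2),\qquad(A_1)_{\tan}=d\nu\cdot d\varphi+dz\cdot d\xi=-\nu\cdot\nabla^2\varphi.$$
Test (3.3) with $\hat\varphi$. By (4.4), $\mathcal T(\Sigma_h,w_h,\hat\varphi)\to0$ and $\|\Sigma_h-\frac sh\mathcal L\kappa\|\to0$. We obtain
$$\int_S(\partial_t^2z-f)\cdot\varphi-\frac1{12}\int_S\mathcal L\kappa:(\nu\cdot\nabla^2\varphi)+\mathcal N(z,\varphi)=0.\tag{4.5}$$
By density this holds for all $\varphi\in H^2(S)^3$, and (4.2) follows.

*Step 4: Uniqueness.* Let $\tilde z$ be another solution in the stated class. In this step constants may depend on $\tilde z$. Put $w=z-\tilde z$ and $\Delta=\|\partial_tw\|_{L^2}+\|w\|_{H^2}$. It suffices to show that $\Delta(t_0)=0$ implies $\Delta=0$ for a short time after $t_0$.

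On such an interval $\tilde z-p$ is small in $C^2$. By Lemma 2.3(b) we may define
$$k=\big(\mathrm{Id}+k_0(\tilde z-p,\cdot)\big)^{-1}k_0(\partial_tz,w).$$
It satisfies $d\tilde z\cdot dk=d\partial_tz\cdot dw$ and
$$\|k\|_{L^2}\lesssim\|w\|_{L^2},\qquad\|k\|_{H^2}+\|\partial_tk\|_{L^2}\lesssim\Delta.$$
The two isometry constraints give $d\tilde z\cdot d\partial_tw=-d\partial_tz\cdot dw$. Thus $\varphi=\partial_tw+k$ satisfies $d\tilde z\cdot d\varphi=0$, and $\mathcal N(z,\varphi)=\mathcal N(w,\varphi)$. Subtracting (4.2) for $\tilde z$ from (4.5) yields
$$\int_S\partial_t^2w\cdot\varphi+\mathcal N(w,\varphi)+\frac1{12}\int_S\big(\mathcal L\tilde\kappa:(\tilde\nu\cdot\nabla^2\varphi)-\mathcal L\kappa:(\nu\cdot\nabla^2\varphi)\big)=0.$$

The contribution of $k$ is $\frac d{dt}\int_S\partial_tw\cdot k+O(\Delta^2)$. For the contribution of $\partial_tw$, differentiate $\nabla^2z=-\Pi^z\nu$ and its analogue for $\tilde z$ in time:
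$$\begin{aligned}-\nu\cdot\nabla^2\partial_tw&=\partial_t\kappa-(\nu\cdot\tilde\nu)\partial_t\tilde\kappa-(\nu\cdot\partial_t\tilde\nu)\Pi^{\tilde z},\\\tilde\nu\cdot\nabla^2\partial_tw&=\partial_t\tilde\kappa-(\nu\cdot\tilde\nu)\partial_t\kappa-(\tilde\nu\cdot\partial_t\nu)\Pi^z.\end{aligned}$$
Here $\nu\cdot\tilde\nu=1-\frac12|\nu-\tilde\nu|^2$, and both $\nu\cdot\partial_t\tilde\nu$ and $\tilde\nu\cdot\partial_t\nu$ are $O(|\nu-\tilde\nu|)$. It follows that $|\mathcal H'|\lesssim\Delta^2$, where
$$\mathcal H=\int_S\Big(\tfrac12|\partial_tw|^2+\partial_tw\cdot k+\tfrac1{24}Q_2(\kappa-\tilde\kappa)+\tfrac1{24}(\mathcal L\kappa:\Pi^z)|\nu-\tilde\nu|^2\Big)+\tfrac12\mathcal N(w,w).$$

We have $\|\nabla^2w\|_{L^2}\le\|\kappa-\tilde\kappa\|_{L^2}+C\|w\|_{H^1}$, and $\mathcal N$ is small. Interpolation gives $\Delta^2\lesssim\mathcal H+C\|w\|_{L^2}^2$. Gronwall's lemma now shows that $\Delta=0$. By uniqueness, the whole family $y_h$ converges. ∎

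**Remark 4.2.** The limit is in general not a rigid motion. Let $\varphi_0\ne0$ be smooth, with $dp\cdot d\varphi_0=0$, and orthogonal in $L^2(S)$ to all affine maps. On a spherical cap one may take an inextensional mode of Rayleigh [14] with angular wave number at least $3$. Let $f=a(t)\varphi_0$ with $a\not\equiv0$ on $[0,T]$. If $z$ were rigid at all times, testing (4.2) with $R\varphi_0$ would give $a(t)\int_S\varphi_0\cdot R\varphi_0=0$. This is impossible, since $R$ is close to $\mathrm{Id}$. So the shell bends by an amount independent of $h$.

## A Existence for Fixed Thickness

We use the following case of the main theorem of Koch [9]. It is applied in the same way in [1, 3].

*Let $\Omega$ be a smooth bounded domain and $U$ an open ball of matrices about $0$. Suppose that $W$ is smooth on $\mathrm{Id}+\overline U$ and that*
$$\int_\Omega D^2W(\mathrm{Id}+A)\nabla v:\nabla v\ge c\|\nabla v\|_{L^2}^2-C\|v\|_{L^2}^2$$
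*for all $v\in H^1(\Omega)^3$ and all continuous $A\colon\overline\Omega\to U$. For smooth compatible data and each integer $j\ge4$, the traction problem of elastodynamics has a unique maximal solution with $\nabla u\in U$ whose space-time derivatives up to order $j$ lie in $L^2(\Omega)$, locally uniformly in time. If its existence time is finite, then $\nabla u$ leaves every compact subset of $U$, or the time integral of $\|\nabla_{x,t}^2u\|_\infty$ diverges.*

Korn's inequality on the cells gives $\|\nabla v\|\lesssim\|e(v)\|+h^{-1}\|v\|$. The coercivity assumption therefore holds on $\Omega_h$ for a ball $U$ whose radius $\delta_1$ is independent of $h$. The compatibility conditions hold to every order, because the initial data are zero and $f$ vanishes for $t\le0$. The continuation criterion does not depend on $j$, so the maximal solution is smooth. This proves Theorem 3.2.
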